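\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Cd}{\overline{C^*}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\vol}{vol}

\title{Projective groups of finite covolume}
\author{Claude}
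\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the structure theorems for divisible convex domains to all discrete groups acting with finite covolume on a properly convex domain. If the domain is indecomposable, then the group preserves no other properly convex domain. If moreover it is not symmetric, then the group is Zariski dense, its proximal limit set is the whole boundary, and almost every boundary point is $C^1$ and strongly extremal. For reflection groups, this extends the finite covolume criterion of Fl\'echelles and Hwang to every invariant domain, and proves their conjecture on the limit set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the discrete groups that act with finite covolume on a \emph{properly convex domain} $\Omega$, that is, on a bounded convex open subset of an affine chart of a real projective space $\PP(V)$ of dimension $d\geq1$. Volume is measured by the Busemann measure $\mu_\Omega$ of the Hilbert metric. A discrete subgroup $\Gamma$ of $\SL^\pm(V)$ preserving $\Omega$ \emph{quasidivides} $\Omega$ if $\Omega/\Gamma$ has finite volume, and \emph{divides} $\Omega$ if $\Omega/\Gamma$ is compact.

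The case of the reflection groups of Vinberg \cite{Vin71} was recently treated by Fl\'echelles and Hwang \cite{FH26}, following Marquis \cite{Mar17}. Their main theorem says that the group $\Gamma_P$ of a Coxeter polytope $P$ of negative type quasidivides its Vinberg domain $\Omega_P$ exactly when $P$ is quasiperfect. They deduce that $\Gamma_P$ then preserves no other properly convex domain, provided $d\geq2$. They leave two problems open. One is whether this uniqueness holds for quasidividing groups in general. The other is their conjecture that the proximal limit set of $\Gamma_P$ fills $\partial\Omega_P$ when $P$ is large and quasiperfect. We solve both problems for arbitrary groups of finite covolume.

\begin{thm}\label{thm:unique}
Let $\Gamma$ quasidivide $\Omega\subset\PP(V)$. There are a finite index subgroup $\Gamma_0$ of $\Gamma$ and a decomposition $V=V_1\oplus\dots\oplus V_r$ into strongly irreducible representations of $\Gamma_0$ such that $\Omega$ is a join of properly convex domains $\Omega_i\subset\PP(V_i)$. Every $\Gamma$-invariant properly convex domain of $\PP(V)$ is one of the $2^{r-1}$ joins of the $\Omega_i$, and is quasidivided by $\Gamma$.

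In particular, if $\Omega$ is indecomposable, then $\Gamma$ is strongly irreducible and $\Omega$ is its only invariant properly convex domain.
\end{thm}

For divisible domains, this goes back to Vey \cite{Vey70} and Benoist \cite{Ben00}. Three further theorems describe an indecomposable divisible domain that is not symmetric. The dividing group is Zariski dense, by Benoist \cite{Ben03}. The domain has rank one, by Zimmer \cite{Zim23}: its boundary contains a \emph{strongly extremal} point, meaning a point that lies on no non-trivial boundary segment. Finally, the proximal limit set $\Lambda_\Gamma$ is the whole boundary, by Blayac \cite{Bla24}. The proofs of these theorems use cocompactness.

In finite volume, results of this kind have required extra hypotheses: strict convexity \cite{CLT15,CM14}, conditions on the ends \cite{Cho10}, or generation by reflections \cite{Mar17,ADLM25,FH26}. We need none of them.

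\begin{thm}\label{thm:rigid}
Let $\Gamma$ quasidivide an indecomposable domain $\Omega$ that is not symmetric. Then:
\begin{enumerate}[(i)]
\item Lebesgue almost every point of $\partial\Omega$ is $C^1$ and strongly extremal;
\item $\Lambda_\Gamma=\partial\Omega$;
\item the Zariski closure of $\Gamma$ contains $\SL(V)$, and $\Aut(\Omega)$ is discrete.
\end{enumerate}
If $\Omega$ is decomposable, the same conclusions hold for each non-symmetric factor $\Omega_i$ in Theorem~\ref{thm:unique} and the group induced on it by $\Gamma_0$.
\end{thm}

\begin{rmk}
Symmetric domains must be excluded: all three conclusions fail for $\SL(3,\Z)$ acting on positive definite quadratic forms. To our knowledge, (i) is new even for divisible domains. The analogous statement for Patterson--Sullivan measures in rank one is due to Blayac \cite{Bla21}.
\end{rmk}

For reflection groups we obtain the following statement. Its first part extends \cite[Thm.~1.1]{FH26}, which we use in the proof, to all invariant domains. Its second part proves Conjectures 7.6 and 7.7 of \cite{FH26}.

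\begin{thm}\label{thm:cox}
Let $P\subset\PP(V)$ be a Coxeter polytope of negative type, with $d\geq2$.
\begin{enumerate}[(i)]
\item Let $\Omega$ be any $\Gamma_P$-invariant properly convex domain. Then $\Gamma_P$ quasidivides $\Omega$ if and only if $P$ is quasiperfect, in which case $\Omega=\Omega_P$.
\item The proximal limit set of $\Gamma_P$ equals $\partial\Omega_P$ if and only if $P$ is large and quasiperfect. In this case, almost every point of $\partial\Omega_P$ is $C^1$ and strongly extremal.
\end{enumerate}
\end{thm}

Our proofs replace cocompactness by Poincar\'e recurrence, as is done in the rank rigidity theorem for Riemannian manifolds of finite volume \cite{Bal85,BS87}. The Hilbert geodesic flow need not preserve any absolutely continuous measure on the unit tangent bundle \cite{Ben04}. It does preserve one on $\Omega\times\partial\Omega^*$, where $\Omega^*$ is the dual domain. This measure is a non-smooth version of the Liouville measure of the Funk metric, whose projective invariance was studied by Faifman \cite{Fai20}. For closed strictly convex manifolds it is related to the Sinai--Ruelle--Bowen measure, on which see \cite{FoK22}. Recurrence produces limits of $\Gamma$ in the space of endomorphisms of $V$. The use of such limits is an idea from \cite{Vey70,Ben03,Zim23}. We show that if a typical boundary point is not extreme, then these limits force the extreme points to lie on the graph of a polynomial map, and $\Omega$ is symmetric.

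The argument gives no description of the ends of $\Omega/\Gamma$. In particular, we do not decide whether $\Gamma$ must be finitely generated.

\subsection*{Organization of the paper}
Section~\ref{sec:geom} fixes notation and states the general facts we quote. Section~\ref{sec:flow} constructs the invariant measure, and Section~\ref{sec:lemmas} draws the consequences of recurrence. Theorems~\ref{thm:unique}, \ref{thm:rigid} and~\ref{thm:cox} are proved in Sections~\ref{sec:unique}, \ref{sec:rigid} and~\ref{sec:cox}.

\section{Convex projective geometry}\label{sec:geom}

Let $V$ be a real vector space of dimension $n=d+1\geq2$. We fix a Euclidean norm on $V$ and the dual norm on $V^*$.

\subsection{Cones and smooth points}
A properly convex domain $\Omega$ lifts to an open convex cone $C\subset V$ that is \emph{sharp}: its closure contains no line. The dual cone is
\[C^*=\{\psi\in V^*\mid\psi>0\text{ on }\Cb\smallsetminus\{0\}\},\]
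and $\Omega^*=\PP(C^*)$. The group $\Aut(\Omega)=\{g\in\SL^\pm(V)\mid gC=C\}$ acts on $\Omega$ by isometries of the Hilbert metric, and on $V^*$ by $g\psi=\psi\circ g^{-1}$. A subgroup of $\SL^\pm(V)$ preserving $\Omega$ meets $\Aut(\Omega)$ in a subgroup of index at most $2$. Finite covolume is unaffected by passing to a subgroup or overgroup of finite index.

We write $x\leq y$ when $y-x\in\Cb$. A linear map $T\colon V\to V$ is \emph{positive} if $T\Cb\subset\Cb$. Order intervals are bounded, so a sequence $(T_j)$ of positive maps is bounded as soon as $(T_jx_j)$ is bounded for some sequence $(x_j)$ converging to a point of $C$. We also use often that an element of $\Cd$ vanishing at a point of $C$ is zero.

On $\partial C$ and $\partial C^*$, ``almost every'' refers to the $d$-dimensional Hausdorff measure, denoted by $\sigma^*$ on $\partial C^*$. A point $\eta\in\partial C$ is \emph{smooth}, or $C^1$, if the elements of $\Cd$ vanishing at $\eta$ form a single ray. We then write $f_\eta$ for the unit vector of this ray, which is the inner normal at $\eta$, and we set
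\[F_\eta=\Cb\cap\ker f_\eta,\qquad L_\eta=\Span F_\eta.\]
Note that $0\leq x\leq y$ and $y\in F_\eta$ imply $x\in F_\eta$. Dually, a smooth point $\psi\in\partial C^*$ has an inner unit normal $\xi_\psi\in\partial C$, and $\Cb\cap\ker\psi=\R_{\geq0}\xi_\psi$. In particular $\xi_\psi$ spans an extreme ray of $\Cb$. Almost every point is smooth \cite[\S2.2]{Sch14}, and the maps $\eta\mapsto f_\eta$ and $\psi\mapsto\xi_\psi$ are continuous on the sets of smooth points.

\begin{lem}\label{lem:gen}
Let $\mathcal B\subset\partial C^*$ be a set of smooth points of full measure. Then the vectors $\xi_\psi$, $\psi\in\mathcal B$, generate $\Cb$ as a closed convex cone. The dual statement holds for the forms $f_\eta$ and $\Cd$.
\end{lem}
\begin{proof}
The cone $K=\{\phi\in V^*\mid\phi(\xi_\psi)\geq0\text{ for all }\psi\in\mathcal B\}$ contains $C^*$. Its boundary contains $\mathcal B$, hence $\partial C^*$ by density. So $K=\Cd$, and we conclude by duality.
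\end{proof}

\subsection{Joins and symmetric domains}
Let $V=\bigoplus_{i=1}^rV_i$, and let $C_i\subset V_i$ be sharp open convex cones. The \emph{joins} of the domains $\PP(C_i)$ are the domains $\PP(\sum_i\epsilon_iC_i)$, where $\epsilon_i=\pm1$. A domain is \emph{indecomposable} if it is not a join with $r\geq2$. The automorphisms of a domain permute its indecomposable factors, so a domain with a strongly irreducible group of automorphisms is indecomposable. An indecomposable domain is \emph{symmetric} if it is a point or if a semisimple subgroup of $\Aut(\Omega)$ acts transitively on it.

\begin{fact}[Koecher, Vinberg; see \cite{FK94}]\label{fact:sym}
An indecomposable symmetric domain with $d\geq2$ is an irreducible Riemannian symmetric space on which $\Aut(\Omega)$ acts by isometries. It is either an ellipsoid or of rank at least $2$.
\end{fact}

\subsection{Limit sets and Zariski closures}
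An element of $\SL^\pm(V)$ is \emph{proximal} if it has an attracting fixed point in $\PP(V)$. The \emph{proximal limit set} $\Lambda_\Gamma$ is the closure of the set of attracting fixed points of elements of $\Gamma$. If $\Gamma$ preserves $\Omega$, then $\Lambda_\Gamma\subset\partial\Omega$.

We denote by $\bG$ the Zariski closure of $\Gamma$ in $\mathrm{GL}(V_\CC)$, by $G$ its group of real points, and by $G^\circ$ the identity component of the Lie group $G$. We call $\Gamma$ \emph{Zariski connected} if $\bG$ is connected. Every $\Gamma$ has a Zariski connected subgroup of finite index. If $\Gamma$ is Zariski connected, then its finite index subgroups and $G^\circ$ are Zariski dense in $\bG$.

\begin{fact}[\cite{Ros56}]\label{fact:ros}
If a connected algebraic subgroup of $\mathrm{GL}(V_\CC)$ has no Zariski open orbit in $\PP(V_\CC)$, then it preserves a non-constant rational function on $\PP(V_\CC)$.
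\end{fact}

\begin{fact}[see \cite{Oni94}]\label{fact:oni}
A connected semisimple complex subgroup of $\SL(V_\CC)$ that acts transitively on $\PP(V_\CC)$ is either $\SL(V_\CC)$ or the group of a symplectic form.
\end{fact}

\section{The geodesic flow}\label{sec:flow}

\subsection{An invariant measure}
Let $\tilde X$ be the set of pairs $(x,\psi)$ where $x\in C$ and $\psi\in\partial C^*$ is smooth. Let $X\subset\Omega\times\partial\Omega^*$ be its quotient by the positive scalings of $x$ and of $\psi$. Define continuous maps on $\tilde X$ by
\[s(x,\psi)=\max\{s>0\mid s\xi_\psi\leq x\},\qquad\eta(x,\psi)=x-s(x,\psi)\xi_\psi\in\partial C\smallsetminus\{0\},\]
and a flow by
\[\Phi_t(x,\psi)=\big(\eta(x,\psi)+e^ts(x,\psi)\xi_\psi,\ \psi\big).\]
It commutes with the scalings and with $\Aut(\Omega)$. On $X$, it moves $[x]$ at constant Hilbert speed along the straight line from $[\eta(x,\psi)]$ to $[\xi_\psi]$.

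Consider the measure on $\tilde X$ given by
\[d\tilde m=\frac{dx\,d\sigma^*(\psi)}{s(x,\psi)\,\psi(x)^d}.\]
By homogeneity, it is invariant under both scalings. For a Borel set $A\subset X$, let $m(A)$ be the $\tilde m$-measure of the part of the preimage of $A$ lying in a Borel fundamental domain for the action $(x,\psi)\mapsto(2^ax,2^b\psi)$ of $\Z^2$. This does not depend on the fundamental domain, and $m$ is in the Lebesgue class.

\begin{prop}\label{prop:measure}
The measure $m$ is invariant under $\Aut(\Omega)$ and under the flow. There is a constant $c$ such that $m(B\times\partial\Omega^*)\leq c\,\mu_\Omega(B)$ for all Borel sets $B\subset\Omega$.
\end{prop}
\begin{proof}
An element $g\in\Aut(\Omega)$ preserves $dx$ and $\psi(x)$. We have $\xi_{g\psi}=g\xi_\psi/|g\xi_\psi|$, so $s(gx,g\psi)=|g\xi_\psi|\,s(x,\psi)$. Since $g$ preserves the volume of $V^*$, its Jacobian on $\partial C^*$ at $\psi$ is also $|g\xi_\psi|$. So $g$ preserves $\tilde m$.

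For fixed $\psi$, the cone $C$ is a union of half-lines directed by $\xi_\psi$. On each of them $\psi(x)$ is constant, and the flow multiplies the coordinate $s$ by $e^t$, so it preserves $ds/s$. Hence the flow preserves $\tilde m$. Both invariance properties pass to $m$.

For $x\in C$, let $K_x=\{\phi\in\Cd\mid\phi(x)\leq1\}$, and let $b$ be the centroid of this convex body. For $\phi\in K_x$, Minkowski's centroid inequality gives $b-(\phi-b)/n\in K_x$. Evaluating on $\xi_\psi$ gives $\phi(\xi_\psi)\leq(n+1)b(\xi_\psi)$. Therefore
\[\frac1{s(x,\psi)}=\max_{\phi\in K_x}\phi(\xi_\psi)\leq(n+1)\,b(\xi_\psi).\]
Now $b(\xi_\psi)$ is the distance from $b$ to the hyperplane supporting $K_x$ at $\psi$. The formula for the volume of a cone with apex $b$ yields
\begin{equation}\label{eq:fibre}
\int_{\partial C^*\cap K_x}\frac{d\sigma^*(\psi)}{s(x,\psi)}\leq n(n+1)\vol(K_x).
\end{equation}

Fix $\ell\in C^*$ and view $\Omega$ in the chart $\{\ell=1\}$. We use the fundamental domain $\{1\leq\ell(x)<2,\ \frac12\leq\psi(x)<1\}$. Since $\vol(K_x)$ is homogeneous of degree $-n$ in $x$, \eqref{eq:fibre} shows that $m(B\times\partial\Omega^*)$ is at most a constant times $\int_B\vol(K_x)\,dx$.

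For $x\in\Omega$, let $\Pi_x\subset(\ker\ell)^*$ be the polar body of $\Omega-x$. The linear map $\phi\mapsto(\phi(x),-\phi|_{\ker\ell})$ sends $K_x$ to the cone of height $1$ over $\Pi_x$, and its determinant does not depend on $x\in\Omega$. So $\vol(K_x)$ is a constant multiple of $\vol(\Pi_x)$. The unit ball $B_x$ of the Hilbert norm at $x$ has polar body $\frac12(\Pi_x-\Pi_x)\supset\frac12\Pi_x$. By the Blaschke--Santal\'o inequality, $\vol(\Pi_x)$ is at most a constant times $1/\vol(B_x)$. Up to a constant, this is the density of $\mu_\Omega$.
\end{proof}

\subsection{Recurrent groups}

\begin{defn}
Let $\Gamma$ be a subgroup of $\Aut(\Omega)$, not necessarily discrete. A point $v\in X$ is \emph{recurrent} if, for each of the two signs, there are $t_j\to\pm\infty$ and $\gamma_j\in\Gamma$ such that $\gamma_j^{-1}\Phi_{t_j}(v)\to v$. The group $\Gamma$ is \emph{recurrent} if almost every point of $X$ is recurrent.
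\end{defn}

\begin{cor}\label{cor:rec}
A subgroup of $\Aut(\Omega)$ that quasidivides $\Omega$ is recurrent.
\end{cor}
\begin{proof}
Such a group $\Gamma$ acts properly discontinuously on $\Omega$, and freely outside a null set. By Proposition~\ref{prop:measure}, $m$ induces a finite flow-invariant measure on the second countable space $X/\Gamma$. Apply the Poincar\'e recurrence theorem.
\end{proof}

\begin{lem}\label{lem:factor}
Let $C=C_1+C_2$ with $C_i\subset V_i$, $V=V_1\oplus V_2$ and $\dim V_1\geq2$. If $\Gamma$ is recurrent and preserves $V_1$ and $V_2$, then the subgroup of $\Aut(\PP(C_1))$ that it induces is recurrent.
\end{lem}
\begin{proof}
The set $\partial C_1^*\times C_2^*$ is open in $\partial C^*$. On it, $(\psi_1,\psi_2)$ is smooth if and only if $\psi_1$ is, and then $\xi_{(\psi_1,\psi_2)}$ is a positive multiple of $\xi_{\psi_1}$. So the continuous map $(x_1+x_2,(\psi_1,\psi_2))\mapsto(x_1,\psi_1)$ commutes with the flows and, up to scalings, with $\Gamma$. It sends recurrent points to recurrent points, and Fubini's theorem concludes.
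\end{proof}

\section{Lemmas}\label{sec:lemmas}

In this section, $\Gamma<\Aut(\Omega)$ is recurrent.

\subsection{Limits of automorphisms}
Two smooth points $\eta\in\partial C$ and $\psi\in\partial C^*$ are \emph{transverse} if $f_\eta(\xi_\psi)>0$. By Lemma~\ref{lem:gen}, each smooth point is transverse to a set of points of positive measure. We write $f\otimes\xi$ for the map $z\mapsto f(z)\xi$.

\begin{prop}\label{prop:limits}
For almost every transverse pair $(\eta,\psi)$:
\begin{enumerate}[(a)]
\item $f_\eta\otimes\xi_\psi$ lies in the closure of $\R_{>0}\Gamma$;
\item $\eta$ lies in the relative interior of $F_\eta$, and there is a positive projection $E$ with image $L_\eta$ such that $\psi\circ E=\psi$.
\end{enumerate}
\end{prop}
\begin{proof}
If $(\eta,\psi)$ is transverse and $u>0$, then no non-zero element of $\Cd$ vanishes at $x=\eta+u\xi_\psi$. So $x\in C$, and $\eta(x,\psi)=\eta$. For fixed $\psi$, the Lipschitz map $(\eta,u)\mapsto x$ has Jacobian $f_\eta(\xi_\psi)>0$, so by the area formula preimages of null sets are null. Hence for almost every transverse pair, there is $u$ such that $(x,\psi)$ is recurrent. Fix such a pair and put $\xi=u\xi_\psi$.

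For each sign, there are $t_j\to\pm\infty$, $g_j\in\R_{>0}\Gamma$ and $b_j>0$ such that
\[x_j:=g_j^{-1}(\eta+e^{t_j}\xi)\to x,\qquad b_j\,\psi\circ g_j\to\psi.\]
By continuity of $\eta(\cdot,\cdot)$, we have $\eta_j:=g_j^{-1}\eta\to\eta$. Evaluating $b_j\psi\circ g_j$ at $\eta_j$ and using $\psi(\eta)=\psi(x)>0$, we get $b_j\to1$. Thus $\psi\circ g_j\to\psi$.

(a) Take $t_j\to+\infty$. The positive maps $e^{-t_j}g_j$ send $x_j$ to $e^{-t_j}\eta+\xi$ and $\eta_j$ to $e^{-t_j}\eta$. So a subsequence converges to a positive map $T$ with $Tx=\xi$ and $T\eta=0$. The form $\psi\circ T\in\Cd$ vanishes at $x$, so it is zero, and $T\Cb\subset\R_{\geq0}\xi$. Hence $T=f\otimes\xi$ for some non-zero $f\in\Cd$ with $f(\eta)=0$. This $f$ is a positive multiple of $f_\eta$.

(b) Take $t_j\to-\infty$. Then $g_jx_j\to\eta$, so we may assume that $g_j$ converges to a positive map $T$ with $Tx=\eta$ and $\psi\circ T=\psi$. As before $f_\eta\circ T=0$, so $T\Cb\subset F_\eta$.

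We claim that $TF_\eta=F_\eta$. Let $w\in F_\eta$ and $w_j=g_j^{-1}w$. Then $w_j\in\Cb$, $f_{\eta_j}(w_j)=0$ and $(\psi\circ g_j)(w_j)=\psi(w)$. If $(w_j)$ were unbounded, a limit of $w_j/|w_j|$ would be a non-zero vector of $F_\eta\cap\ker\psi$, contrary to transversality. So a subsequence converges to some $w'\in F_\eta$, and $Tw'=w$. This proves the claim.

It follows that $T\colon V\to L_\eta$ is onto, hence open, so $\eta=Tx$ is interior to $F_\eta$. Moreover $A=T|_{L_\eta}$ is an automorphism of $L_\eta$ that preserves $F_\eta$ and $\psi$. Take $E=A^{-1}T$.
\end{proof}

We call a transverse pair \emph{good} if it satisfies (a). By Fubini's theorem, almost every $\psi$ belongs to a good pair, and so does almost every $\eta$.

\begin{cor}\label{cor:extreme}
The set $\Lambda_\Gamma$ contains all the extreme points of $\overline\Omega$.
\end{cor}
\begin{proof}
For a good pair, $f_\eta\otimes\xi_\psi$ has rank one and a positive eigenvalue. The elements of $\R_{>0}\Gamma$ close to it are therefore proximal, with attracting fixed points close to $[\xi_\psi]$. So $[\xi_\psi]\in\Lambda_\Gamma$ for almost every $\psi$. By Lemma~\ref{lem:gen}, $\overline\Omega$ is the convex hull of the compact set $\Lambda_\Gamma$.
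\end{proof}

\subsection{A criterion for symmetry}
For dividing groups, the existence of an open orbit of the Zariski closure is a step in \cite{Ben03}. Here we derive it from recurrence.

\begin{lem}\label{lem:sym}
Suppose that $\Gamma$ is irreducible and Zariski connected. Then $\bG$ is semisimple and irreducible on $V_\CC$. If $G^\circ$ preserves $C$, then $\Omega$ is symmetric.
\end{lem}
\begin{proof}
An endomorphism of $V$ commuting with $\Gamma$ commutes with a map of rank one, by Proposition~\ref{prop:limits}. So it has a real eigenvector, and is scalar by Schur's lemma. Thus $\bG$ is a connected irreducible subgroup of $\SL(V_\CC)$, hence semisimple.

Let $R$ be a $\bG$-invariant rational function on $\PP(V_\CC)$, seen as a function on $V_\CC$ of degree $0$. If $(x,\psi)$ is recurrent and $R$ is regular at $x$, then $R(x+u_j\xi_\psi)\to R(x)$ for some $u_j\to+\infty$. A rational function of one variable has a limit at infinity, so
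\[R(x)=\lim_{u\to+\infty}R(x+u\xi_\psi).\]
For almost every $\psi$, this holds for almost every $x\in C$. The right-hand side is constant on the lines directed by $\xi_\psi$, so the derivative of $R$ along $\xi_\psi$ vanishes identically. By Lemma~\ref{lem:gen}, $R$ is constant.

By Fact~\ref{fact:ros}, $\bG$ has a Zariski open orbit. It meets $\Omega$, so the $G^\circ$-orbit of some point of $\Omega$ is open. If $G^\circ$ preserves $C$, it acts on $\Omega$ by isometries. The open orbit is then also closed in $\Omega$, so it equals $\Omega$.
\end{proof}

\section{Uniqueness of the invariant domain}\label{sec:unique}

\begin{lem}\label{lem:minmax}
Let $\Gamma<\Aut(\Omega)$ be recurrent. A $\Gamma$-invariant sharp open convex cone $C'$ that meets $C$ is equal to $C$.
\end{lem}
\begin{proof}
Let $x\in C\cap C'$. For a good pair $(\eta,\psi)$, the vector $f_\eta(x)\xi_\psi$ lies in $\overline{C'}$, and $f_\eta(x)>0$. By Lemma~\ref{lem:gen}, $C\subset C'$. Now let $\phi\in C'^*\subset C^*$. For a good pair, $\phi\circ(f_\eta\otimes\xi_\psi)=\phi(\xi_\psi)f_\eta$ lies in $\overline{C'^*}$, and $\phi(\xi_\psi)>0$. By Lemma~\ref{lem:gen} again, $C^*\subset C'^*$. So $C=C'$.
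\end{proof}

\begin{lem}\label{lem:split}
Let $\Gamma<\Aut(\Omega)$ be recurrent. Every invariant subspace $Z\subset V$ has an invariant complement $Z'$ such that $\Cb=(\Cb\cap Z)+(\Cb\cap Z')$.
\end{lem}
\begin{proof}
Let $N$ be the $\Gamma$-invariant set of smooth points $\eta$ such that $f_\eta|_Z\neq0$. Let
\[Z'=\{z\in V\mid f_\eta(z)=0\text{ for almost every }\eta\in N\}.\]
This is an invariant subspace. A vector of $Z\cap Z'$ is killed by almost every $f_\eta$, so $Z\cap Z'=\{0\}$ by Lemma~\ref{lem:gen}.

Almost every $\psi$ forms a good pair with almost every point transverse to it. Consider such a $\psi$, and suppose $\xi_\psi\notin Z'$. Then $\psi$ is transverse to a subset of $N$ of positive measure, so there is a good pair $(\eta,\psi)$ with $\eta\in N$. The map $f_\eta\otimes\xi_\psi$ preserves $Z$ and is non-zero on it, so $\xi_\psi\in Z$. Thus $\xi_\psi\in Z\cup Z'$ for almost every $\psi$, and Lemma~\ref{lem:gen} concludes.
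\end{proof}

\begin{prop}\label{prop:vey}
Let $\Gamma<\Aut(\Omega)$ be recurrent. There is a decomposition $V=\bigoplus_iV_i$ into irreducible subspaces such that $C=\sum_iC_i$, with $C_i$ a sharp open convex cone of $V_i$. For any such decomposition, every $\Gamma$-invariant sharp open convex cone of $V$ is of the form $\sum_i\epsilon_iC_i$ with $\epsilon_i=\pm1$.
\end{prop}
\begin{proof}
Choose a decomposition into non-zero invariant subspaces with $\Cb=\sum_i\Cb\cap V_i$ and with as many terms as possible. Let $C_i$ be the interior of $\Cb\cap V_i$ in $V_i$. Suppose that $Z$ is a non-zero proper invariant subspace of some $V_i$, and take $Z'$ as in Lemma~\ref{lem:split}. The extreme rays of $\Cb\cap V_i$ are extreme in $\Cb$, so each lies in $Z$ or in $Z'\cap V_i$. This refines the decomposition, a contradiction.

Let $C'$ be an invariant sharp open convex cone, and fix $i$. Each $\xi_\psi$ is extreme, so it lies in one of the summands. By Lemma~\ref{lem:gen}, there is a good pair $(\eta,\psi)$ with $\xi_\psi\in V_i$. Apply $f_\eta\otimes\xi_\psi$ to a point of $C'\smallsetminus\ker f_\eta$. We get $\epsilon_i\xi_\psi\in\overline{C'}$ for some sign $\epsilon_i$. The orbit $\Gamma\xi_\psi$ contains a basis of $V_i$. The sum $x_i$ of this basis satisfies $x_i\in C_i$ and $\epsilon_ix_i\in\overline{C'}$.

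The involution $\epsilon=\bigoplus_i\epsilon_i\mathrm{Id}_{V_i}$ commutes with $\Gamma$, and $\sum_ix_i\in C\cap\epsilon\overline{C'}$. So the invariant cone $\epsilon C'$ meets $C$, and $C'=\epsilon C$ by Lemma~\ref{lem:minmax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\Gamma_0$ be a Zariski connected subgroup of finite index of $\Gamma\cap\Aut(\Omega)$. It is recurrent by Corollary~\ref{cor:rec}, so Proposition~\ref{prop:vey} gives the decomposition. The $V_i$ are strongly irreducible because $\Gamma_0$ is Zariski connected.

Let $\Omega'=\PP(C')$ be a $\Gamma$-invariant properly convex domain. The stabilizer of $C'$ in $\Gamma_0$ has index at most $2$, so it is recurrent and irreducible on each $V_i$. Proposition~\ref{prop:vey} gives $\Omega'=\epsilon\Omega$, with $\epsilon=\bigoplus_i\epsilon_i\mathrm{Id}_{V_i}$. Since $\epsilon$ commutes with $\Gamma_0$, the group $\Gamma_0$ quasidivides $\Omega'$, and so does $\Gamma$.
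\end{proof}

\section{Faces of quasidivisible domains}\label{sec:rigid}

Until the proof of Theorem~\ref{thm:rigid}, the group $\Gamma<\Aut(\Omega)$ is recurrent, irreducible and Zariski connected.

Call a smooth point $\eta\in\partial C$ \emph{generic} if it lies in the relative interior of $F_\eta$ and if, for almost every $\psi$ transverse to $\eta$, some positive projection $E$ onto $L_\eta$ satisfies $\psi\circ E=\psi$. The set of generic points is $\Gamma$-invariant, and it has full measure by Proposition~\ref{prop:limits}. We fix a generic point $\eta$ and write $f$, $F$, $L$ for $f_\eta$, $F_\eta$, $L_\eta$.

\subsection{Slices parallel to a generic face}

\begin{lem}\label{lem:apex}
For each $x\in V$ with $f(x)>0$, the set $\{w\in L\mid w\leq x\}$ has a largest element $q(x)$. Moreover, there is a positive projection $E$ onto $L$, depending on $x$, such that $Ex=q(x)$.
\end{lem}
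\begin{proof}
Since $\eta$ is smooth, the linear forms that are non-negative on the open convex cone $C+L$ are the non-negative multiples of $f$. So $C+L=\{f>0\}$, and $x+L$ meets $C$.

Fix $\phi\in C^*$, and let $p$ minimize $\phi$ on $\Cb\cap(x+L)$. Define a linear form on $L\oplus\R p$ by $w+tp\mapsto\phi(w)$. It is non-negative on $\Cb\cap(L\oplus\R p)$. Indeed, $w+tp\in\Cb$ forces $t\geq0$; the case $t=0$ is clear, and for $t>0$ we have $\phi(p+w/t)\geq\phi(p)$. As $L\oplus\R p$ meets $C$, the Hahn--Banach theorem extends this form to some $\psi\in\Cd$. Then $\psi(p)=0$, so $\psi\in\partial C^*$, and $\psi$ is positive on $F\smallsetminus\{0\}$.

A smooth point $\psi'\in\partial C^*$ close to $\psi$ is also positive on $F\smallsetminus\{0\}$. So $\xi_{\psi'}\notin F$, which means that $\psi'$ is transverse to $\eta$. Since $\eta$ is generic, there are $\psi_j\to\psi$ and positive projections $E_j$ onto $L$ with $\psi_j\circ E_j=\psi_j$. For $z\in\Cb$, we have $E_jz\in F$ and $\psi_j(E_jz)=\psi_j(z)$, so $(E_jz)$ is bounded. A subsequence of $(E_j)$ therefore converges to a positive projection $E$ onto $L$ with $\psi\circ E=\psi$.

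Now $Ep\in F$ and $\psi(Ep)=0$, so $Ep=0$. Hence $Ex=x-p\leq x$. If $w\in L$ and $w\leq x$, then $w=Ew\leq Ex$. So $q(x)=Ex$ is the largest element.
\end{proof}

Set $p(x)=x-q(x)\in\Cb$. For $x,y\in\{f>0\}$, $w\in L$ and $t>0$, the definition of $q$ gives
\[p(x+w)=p(x),\qquad p(tx)=tp(x),\qquad p(x+y)\leq p(x)+p(y).\]
So $\phi\circ p$ is convex for every $\phi\in\Cd$, and $p$ is continuous. If moreover $x\in\Cb$, then $0\leq q(x)\leq x$ and $0\leq p(x)\leq x$.

As an example, let $C$ be the cone of positive definite symmetric matrices. Then $q$ is the Schur complement $\left(\begin{smallmatrix}M&y\\y^T&z\end{smallmatrix}\right)\mapsto M-yy^T/z$, which is polynomial on $\{z=1\}$. We will show that $q$ is polynomial on $\{f=1\}$ whenever $\dim L\geq2$.

\begin{lem}\label{lem:two}
Let $\eta'$ be another generic point, with data $f'$, $F'$, $L'$, and assume $F'\neq F$.
\begin{enumerate}[(i)]
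\item If $\dim L\geq2$, then $L\cap L'\neq\{0\}$.
\item The function $f'\circ p$ is invariant under the translations by $L'\cap\ker f$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $f(\eta')>0$, since $\eta'$ is smooth and $f\neq f'$. Take a positive projection $E$ onto $L$ with $E\eta'=q(\eta')$. Then $0\leq E\eta'\leq\eta'$, so $E\eta'\in F'$. Every $z\in F'$ satisfies $z\leq c\eta'$ for some $c>0$, because $\eta'$ is interior to $F'$. So $0\leq Ez\leq cE\eta'$, and $Ez\in F'$. This shows that $E(L')\subset L\cap L'$. Symmetrically, there is a positive projection $E'$ onto $L'$ with $E'(L)\subset L\cap L'$.

(i) If $L\cap L'=\{0\}$, then $E\eta'=0$. For all $\phi\in\Cd$, the form $\phi\circ E\in\Cd$ then vanishes at $\eta'$, so it is a multiple of $f'$. Hence $E$ has rank one.

(ii) Let $\ell$ be a linear form on $L'$ that is non-negative on the convex cone $F'+(L\cap L')$. Then $\ell\circ E'$ lies in $\Cd$ and vanishes on $L$, so it is a non-negative multiple of $f$. Thus $\ell$ is a non-negative multiple of $f|_{L'}$. By duality, $F'+(L\cap L')$ contains the open half-space $L'\cap\{f>0\}$.

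Write a point $z$ of this half-space as $z'+w$, with $z'\in F'$ and $w\in L$. Then $p(z)=p(z')$ and $0\leq p(z')\leq z'$. So the function $h=f'\circ p$ vanishes at $z$. For $v\in L'\cap\ker f$, $f(x)>0$ and $t>0$, we deduce
\[h(x+t\eta'+v)\leq h(x)+h(t\eta'+v)=h(x).\]
Letting $t\to0$ gives $h(x+v)\leq h(x)$. The same holds for $-v$, so $h(x+v)=h(x)$.
\end{proof}

\subsection{Non-trivial generic faces force symmetry}

\begin{lem}\label{lem:open}
Suppose $\dim L\geq2$, and let $\zeta\in V^*\smallsetminus\R f$. The set $O_\zeta$ of those $g\in G$ such that $\zeta$ and $f$ are linearly independent on $gL$ is Zariski open and non-empty.
\end{lem}
\begin{proof}
Openness is clear. Suppose $O_\zeta$ is empty. Whenever $f|_{gL}\neq0$, there is then a unique real number $\theta(g)$ such that $\zeta=\theta(g)f$ on $gL$.

Let $\delta$ be the minimum of $\dim(gL\cap g'L)$ over $G\times G$. It is attained on a Zariski open set, hence on $\Gamma\times\Gamma$. So $\delta\geq1$ by Lemma~\ref{lem:two}(i), applied to two translates of $\eta$. The set
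\[U=\{(g,g')\in G\times G\mid\dim(gL\cap g'L\cap\ker f)<\delta\}\]
is Zariski open. It is non-empty: take $(g,g')$ realizing $\delta$, and use irreducibility to translate $gL\cap g'L$ out of $\ker f$.

For $(g,g')\in U$, the form $f$ is non-zero on $gL\cap g'L$, so $\theta(g)=\theta(g')$. Fix $g'$ in the second projection of $U$. Then $\zeta-\theta(g')f$ vanishes on $gL$ for all $g$ in a non-empty Zariski open set, hence for all $g\in G$. By irreducibility $\zeta=\theta(g')f$, a contradiction.
\end{proof}

The next proof uses the classical principle, familiar from the Darmois--Skitovich theorem, that linear relations between functions invariant in different directions force polynomiality.

\begin{lem}\label{lem:poly}
If $\dim L\geq2$, then $p$ and $q$ are polynomial on $\A=\{f=1\}$.
\end{lem}
\begin{proof}
Let $H=\ker f$. Differential operators on $\A$ with constant complex coefficients identify with polynomials on $\mathrm{Hom}(H,\CC)$, the operator $\partial_v$ corresponding to $\zeta\mapsto\zeta(v)$. Let $\mathcal I$ be the ideal of those operators that annihilate $p|_\A$ in the sense of distributions.

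Let $\zeta\in\mathrm{Hom}(H,\CC)$ be non-zero. Its real or imaginary part is non-zero; extend that part to a form $\zeta_1\in V^*\smallsetminus\R f$. By Lemma~\ref{lem:open}, $\Gamma\cap O_{\zeta_1}$ is Zariski dense in $G$. By irreducibility, it contains elements $\gamma_1,\dots,\gamma_n$ such that the forms $\gamma_if$ are a basis of $V^*$.

For each $i$, we have $\gamma_iF\neq F$, and there is $v_i\in\gamma_iL\cap H$ with $\zeta_1(v_i)\neq0$. By Lemma~\ref{lem:two}(ii), $\partial_{v_i}$ annihilates $(\gamma_if)\circ p$. Hence $\partial_{v_1}\cdots\partial_{v_n}$ belongs to $\mathcal I$. It does not vanish at $\zeta$.

Thus $\mathcal I$ has no common zero outside the origin. By the Nullstellensatz, it contains all monomials of some degree. So $p|_\A$ is polynomial, and so is $q|_\A$.
\end{proof}

\begin{prop}\label{prop:dich}
If $\dim L\geq2$, then $\Omega$ is symmetric.
\end{prop}
\begin{proof}
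Choose $k>\deg q|_\A$. The formula $Q(x)=f(x)^kq(x/f(x))$ defines a polynomial map on $V$ that vanishes on $\ker f$. If $Q(x)=0$ and $f(x)\neq0$, then $x/f(x)=p(x/f(x))\in\Cb$.

Let $\xi$ span an extreme ray of $\Cb$. If $f(\xi)>0$, then $0\leq q(\xi)\leq\xi$ forces $q(\xi)\in\R\xi\cap L=\{0\}$. So $Q(\xi)=0$ in all cases. Since $\Gamma$ permutes the extreme rays, Zariski density gives $Q(g\xi)=0$ for all $g\in G$. Therefore $g\xi\in\Cb\cup-\Cb$ whenever $f(g\xi)\neq0$.

By irreducibility, the analytic function $g\mapsto f(g\xi)$ is non-zero on a dense subset of $G^\circ$. So the connected set $G^\circ\xi$ lies in $(\Cb\cup-\Cb)\smallsetminus\{0\}$, and hence in $\Cb$. The extreme rays generate $\Cb$, so $G^\circ$ preserves $C$. We conclude by Lemma~\ref{lem:sym}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
The conclusions pass from a finite index subgroup to the whole group. By Theorem~\ref{thm:unique}, Corollary~\ref{cor:rec} and, in the case of a factor, Lemma~\ref{lem:factor}, we may assume that $\Gamma<\Aut(\Omega)$ is recurrent, irreducible and Zariski connected, and that $\Omega$ is not symmetric.

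(i) By Proposition~\ref{prop:dich}, $F_\eta$ is a ray for every generic point $\eta$. So $[\eta]$ has a unique supporting hyperplane, which meets $\overline\Omega$ only at $[\eta]$. Every boundary segment lies in a supporting hyperplane, so $[\eta]$ is strongly extremal.

(ii) By (i), the extreme points are dense in $\partial\Omega$. By Corollary~\ref{cor:extreme}, $\Lambda_\Gamma=\partial\Omega$.

(iii) This deduction from (ii) follows Benoist \cite{Ben00}. Let $Y\subset\PP(V_\CC)$ be a closed orbit of $\bG$. It spans $V_\CC$ by Lemma~\ref{lem:sym}. Iterating a proximal element of $\Gamma$ on a point of $Y$ outside its repelling hyperplane shows that $Y$ contains its attracting fixed point. So $\partial\Omega=\Lambda_\Gamma\subset Y$. In particular, $Y$ is the orbit of a real point, so it is a smooth variety defined over $\R$, and $\dim Y\geq d-1$.

Suppose $\dim Y=d-1$. Then $Y\cap\PP(V)$ is a $G$-invariant manifold of dimension $d-1$. By invariance of domain, $\partial\Omega$ is open and closed in it. So $G^\circ$ preserves $\partial\Omega$, hence $\Omega$ and $C$. This contradicts Lemma~\ref{lem:sym}.

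Therefore $Y=\PP(V_\CC)$. By Fact~\ref{fact:oni}, $\bG$ is either $\SL(V_\CC)$ or symplectic. In the second case, taking a real or imaginary part, $\Gamma$ preserves a non-zero alternating form $\omega$ on $V$, which is non-degenerate by irreducibility. The sharp open convex cone $\{x\mid\omega(x,\cdot)\in C^*\}$ is then $\Gamma$-invariant, so it equals $\pm C$ by Proposition~\ref{prop:vey}. This gives $\omega(x,x)\neq0$ for $x\in C$, which is absurd. So $\bG=\SL(V_\CC)$.

Finally, the Lie algebra of the closed group $\Aut(\Omega)$ is normalized by $\Gamma$, so it is an ideal of $\mathfrak{sl}(V)$. It is a proper ideal, hence zero. \qed

\section{Finite volume Coxeter polytopes}\label{sec:cox}

We use the terminology of \cite[\S4]{FH26}. A \emph{Coxeter polytope} $P$ is a projective polytope with reflections in its facets that satisfy Vinberg's conditions. They generate a discrete group $\Gamma_P$, isomorphic to a Coxeter group $W_P$. The interior of $\Gamma_P\cdot P$ is the \emph{Vinberg domain} $\Omega_P$, and it is properly convex exactly when $P$ is of \emph{negative type}. The polytope is \emph{quasiperfect} if each of its vertices is elliptic or parabolic. It is \emph{large} if each irreducible component of $W_P$ has a finite index subgroup with a non-abelian free quotient.

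\begin{fact}\label{fact:FH}
Let $P$ be a Coxeter polytope of negative type, with $d\geq2$.
\begin{enumerate}[(i)]
\item $\Gamma_P$ quasidivides $\Omega_P$ if and only if $P$ is quasiperfect. In this case $\Omega_P$ is the only invariant properly convex domain \cite[Thms.~1.1 and~1.3]{FH26}.
\item If $P$ is large and quasiperfect, then $\Gamma_P$ is strongly irreducible \cite{Vin71,Mar17}; see \cite[Facts~3.13 and~4.10]{FH26}.
\item If $\Lambda_{\Gamma_P}=\partial\Omega_P$, then $P$ is large and quasiperfect \cite[Cor.~7.5]{FH26}.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Iwa66}]\label{fact:iwa}
An irreducible Riemannian symmetric space that contains a totally geodesic hypersurface has constant curvature.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:cox}]
(i) If $\Gamma_P$ quasidivides $\Omega$, then it quasidivides the invariant domain $\Omega_P$, by Theorem~\ref{thm:unique}. So $P$ is quasiperfect by Fact~\ref{fact:FH}(i). The same fact gives the converse and the equality $\Omega=\Omega_P$.

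(ii) One implication is Fact~\ref{fact:FH}(iii). Suppose that $P$ is large and quasiperfect. Then $\Gamma_P$ quasidivides $\Omega_P$ and is strongly irreducible, so $\Omega_P$ is indecomposable. If $\Omega_P$ is not symmetric, Theorem~\ref{thm:rigid} applies.

If $\Omega_P$ is symmetric, the wall of a generating reflection is the fixed set of an isometry, so it is a totally geodesic hypersurface. By Facts~\ref{fact:sym} and~\ref{fact:iwa}, $\Omega_P$ is an ellipsoid. All its boundary points are then $C^1$ and strongly extremal, and they lie in $\Lambda_{\Gamma_P}$ by Corollaries~\ref{cor:rec} and~\ref{cor:extreme}.
\end{proof}

\begin{rmk}
The hypothesis $d\geq2$ is needed in both parts. For $d=1$, the infinite dihedral group $\Gamma_P$ preserves two complementary segments, and its limit set is $\partial\Omega_P$ although it is not large.
\end{rmk}

\begin{thebibliography}{ADLM25}
\bibitem[ADLM25]{ADLM25} J. Audibert, S. Douba, G.-S. Lee and L. Marquis, \emph{Zariski-closures of linear reflection groups}, arXiv:2504.01494.
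\bibitem[Bal85]{Bal85} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985).
\bibitem[Ben00]{Ben00} Y. Benoist, \emph{Automorphismes des c\^ones convexes}, Invent. Math. 141 (2000).
\bibitem[Ben03]{Ben03} Y. Benoist, \emph{Convexes divisibles II}, Duke Math. J. 120 (2003).
\bibitem[Ben04]{Ben04} Y. Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.
\bibitem[Bla21]{Bla21} P.-L. Blayac, \emph{Patterson--Sullivan densities in convex projective geometry}, arXiv:2106.08089.
\bibitem[Bla24]{Bla24} P.-L. Blayac, \emph{The boundary of rank-one divisible convex sets}, Bull. Soc. Math. France 152 (2024), arXiv:2106.07581.
\bibitem[BS87]{BS87} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987).
\bibitem[Cho10]{Cho10} S. Choi, \emph{The convex real projective orbifolds with radial or totally geodesic ends: the closedness and openness of deformations}, arXiv:1011.1060.
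\bibitem[CLT15]{CLT15} D. Cooper, D. Long and S. Tillmann, \emph{On convex projective manifolds and cusps}, Adv. Math. 277 (2015).
\bibitem[CM14]{CM14} M. Crampon and L. Marquis, \emph{Finitude g\'eom\'etrique en g\'eom\'etrie de Hilbert}, Ann. Inst. Fourier 64 (2014); erratum with P.-L. Blayac in arXiv:1202.5442.
\bibitem[Fai20]{Fai20} D. Faifman, \emph{A Funk perspective on billiards, projective geometry and Mahler volume}, arXiv:2012.12159.
\bibitem[FH26]{FH26} B. Fl\'echelles and S. Hwang, \emph{Projective reflection groups of finite covolume}, arXiv:2601.22067.
\bibitem[FK94]{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford Univ. Press, 1994.
\bibitem[FoK22]{FoK22} P. Foulon and I. Kim, \emph{Sinai--Ruelle--Bowen measure entropy of geodesic flow on convex projective surfaces}, arXiv:2206.11553.
\bibitem[Iwa66]{Iwa66} N. Iwahori, \emph{On discrete reflection groups on symmetric Riemannian manifolds}, in Proc. U.S.--Japan Seminar in Differential Geometry (Kyoto, 1965), Nippon Hyoronsha, 1966.
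\bibitem[Mar17]{Mar17} L. Marquis, \emph{Coxeter group in Hilbert geometry}, Groups Geom. Dyn. 11 (2017).
\bibitem[Oni94]{Oni94} A. L. Onishchik, \emph{Topology of transitive transformation groups}, Johann Ambrosius Barth, 1994.
\bibitem[Ros56]{Ros56} M. Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. 78 (1956).
\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem[Vey70]{Vey70} J. Vey, \emph{Sur les automorphismes affines des ouverts convexes saillants}, Ann. Scuola Norm. Sup. Pisa 24 (1970).
\bibitem[Vin71]{Vin71} \`E. B. Vinberg, \emph{Discrete linear groups that are generated by reflections}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).
\bibitem[Zim23]{Zim23} A. Zimmer, \emph{A higher-rank rigidity theorem for convex real projective manifolds}, Geom. Topol. 27 (2023), arXiv:2001.05584.
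\end{thebibliography}

\end{document}
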